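\documentclass[a4paper,11pt,leqno]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{coroll}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\mc}{\mathcal}
\newcommand{\A}{\mathcal{A}}
\newcommand{\tA}{\widetilde{\mathcal{A}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\Id}{{\rm Id}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\def\d{\partial}

\title{\Large\bfseries Observability estimates for multi-dimensional wave equations\\ with non-Lipschitz coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

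\begin{document}

\maketitle

\subsubsection*{Abstract}
{\small We prove that the geometric control condition implies internal and boundary observability for wave equations in dimension $N\geq2$ whose coefficients may have unbounded gradients. The regularity assumption is a scale invariant integral condition, which for $N=1$ is the integrability of the derivative. It holds in $\mc C^1$, in $H^s$ for $s>(N+1)/2$ and in all the Besov spaces $B^{1+(N-1)/p}_{p,1}$, and it does not imply H\"older continuity. The estimates lose no derivative, and they are stable under perturbation of the coefficients. We also show that the threshold is exact. In every Besov space $B^s_{p,q}$ below it, in particular in the Zygmund class, an arbitrarily small perturbation of a constant density can produce an infinite loss of derivatives in arbitrarily small domains. So the intermediate regime of finite loss, found by Fanelli and Zuazua in one dimension, disappears for $N\geq 2$.}

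\section{Introduction and main results}

\subsection{Motivations}

The subject of this paper is the observability of waves in a medium whose coefficients are not Lipschitz, in space dimension $N\geq2$.

Let $\Omega\subset\R^N$ be a smooth, bounded and connected open set, with outer normal $\nu$. We consider the problem
$$
\left\{\begin{array}{ll}
\rho(x)\,\d_t^2u-\dv\bigl(A(x)\nabla u\bigr)=0 & \quad\mbox{in }\;\R\times\Omega\\[1ex]
u=0 & \quad\mbox{on }\;\R\times\d\Omega\\[1ex]
(u,\d_tu)_{|t=0}\in H^1_0(\Omega)\times L^2(\Omega)\,. &
\end{array}\right.\leqno(W\!E)
$$
The function $\rho$ and the real symmetric matrix $A$ are defined on $\R^N$, and
$$
0<\rho_*\leq\rho(x)\leq\rho^*\,,\qquad 0<a_*\,\Id\leq A(x)\leq a^*\,\Id\,.\leqno(H)
$$
The energy $E(u)=\frac12\int_\Omega\bigl(\rho|\d_tu|^2+A\nabla u\cdot\nabla\bar u\bigr)dx$ does not depend on time. Let $\Theta\subset\overline\Omega$ and $\Gamma\subset\d\Omega$ be relatively open sets, not both empty. The \emph{observability estimate} in time $T$ is the inequality
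\begin{equation}\label{obs}
E(u)\,\leq\,C\,\mc O_T(u)\,,\qquad \mc O_T(u):=\int_0^T\!\!\int_\Theta|\d_tu|^2\,dx\,dt+\int_0^T\!\!\int_\Gamma|\d_\nu u|^2\,dS\,dt\,.
\end{equation}
The cases $\Gamma=\emptyset$ and $\Theta=\emptyset$ are dual to exact controllability from the interior and from the boundary \cite{Lions}.

\medbreak
For $N=1$ the role of regularity is well understood. Estimate \eqref{obs} holds for $BV$ coefficients \cite{FCZ} and can fail for H\"older ones \cite{CZ}. Fanelli and Zuazua \cite{FZ} described what happens in between, in terms of \emph{integral} moduli of continuity. There is no loss in the integral Zygmund class $B^1_{1,\infty}$. There is a finite loss of derivatives in the log-Lipschitz and log-Zygmund classes, and in general an infinite loss beyond them. Their positive results rest on sidewise energy estimates, which exchange $t$ and $x$. They left open the corresponding problem for $N\geq2$ (see \cite[Section 6]{FZ}, and also \cite{BDL3}).

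For $N\geq2$ geometry enters. Bardos, Lebeau and Rauch \cite{BLR} proved \eqref{obs} for smooth coefficients under the Geometric Control Condition (GCC), which is essentially necessary \cite{BG}. Burq \cite{Burq} lowered the regularity to $\mc C^2$. Burq, Dehman and Le Rousseau reached $\mc C^1$ metrics and their small Lipschitz perturbations, first on closed manifolds \cite{BDL1} and then with a boundary \cite{BDL2}. Multiplier methods apply to rougher media with a special structure. Dehman and Ervedoza \cite{DE} treat continuous densities with a one-sided bound on the derivative along the multiplier field; see \cite{EIMO} for a multiplier approach that includes interfaces.

Thus in one dimension it is enough that the derivative of the coefficients be integrable, while the quoted results under the GCC require it to be bounded. Our purpose is to find the integral condition for $N\geq2$. A ray is deflected by the integral of the gradient of the coefficients along its path, and restricting an $L^p$ function to a curve costs $(N-1)/p$ derivatives. This suggests the critical index
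\begin{equation}\label{sp}
s_p\,:=\,1+\frac{N-1}{p}\,.
\end{equation}
We prove that the theorem of Bardos, Lebeau and Rauch holds at this regularity, and that $s_p$ is the exact threshold.

\subsection{Main results}

For a nonnegative measure or function $m$ on $\R^N$, and for $f\in L^1_{loc}(\R^N)$, set
$$
[m]:=\sup_{x\in\R^N,\;r>0}\frac{m\bigl(B(x,r)\bigr)}{r}\,,\qquad
|f|_\K:=\sup\Bigl\{\int|f|\,m\,dx\;:\;0\leq m\in L^1_{loc}\,,\;[m]\leq1\Bigr\}.
$$
Let $\tA$ be the space of the functions $f\in W^{1,1}_{loc}(\R^N)$ for which
$$
\|f\|_\A\,:=\,\|f\|_{L^\infty}+|\nabla f|_\K
$$
is finite. Let $\A$ be the closure of $\R+\mc C^\infty_c(\R^N)$ in $\tA$. The norm is invariant under dilations, and for $N=1$ one has $|f'|_\K=\frac12\|f'\|_{L^1}$.

We shall see in subsection \ref{ss:A} that the elements of $\A$ are continuous, and that their gradients can be integrated along the curves of the next definition. Put
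$$
H(x,\xi):=\bigl(A(x)\xi\cdot\xi/\rho(x)\bigr)^{1/2}\,.
$$

\begin{defin}\label{d:ray}
A \emph{ray} consists of a Lipschitz curve $x:[0,T]\to\overline\Omega$, a function $\xi\in BV(]0,T[\,;\R^N)$ and a finite measure $\kappa\geq0$ carried by $\{t\in\,]0,T[\;:x(t)\in\d\Omega\}$, such that
$$
H(x,\xi)=1\,,\qquad \dot x=\d_\xi H(x,\xi)\,,\qquad d\xi=-\,\d_xH(x,\xi)\,dt-\nu(x)\,d\kappa\,.
$$
The triple $(\Theta,\Gamma,T)$ satisfies the \emph{GCC} if every ray meets $\Theta$ at some time in $]0,T[\,$, or else has $\kappa\bigl(\{t:x(t)\in\Gamma\}\bigr)>0$.
\end{defin}

The measure $\kappa$ is the impulse given by the wall, as in the theory of elastic impacts \cite{Sch}. Its atoms are the specular reflections, and its diffuse part keeps a gliding ray on the boundary. A nonzero impulse on $\Gamma$ plays the role of the non-diffractive point of \cite{BLR}. Rays need not be determined by their initial data.

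\begin{thm}\label{th:main}
Let $\rho$ and the entries of $A$ belong to $\A$ and satisfy $(H)$. If $(\Theta,\Gamma,T)$ satisfies the GCC, there is $C>0$ such that every solution of $(W\!E)$ verifies
\begin{equation}\label{two}
C^{-1}\,E(u)\,\leq\,\mc O_T(u)\,\leq\,C\,E(u)\,.
\end{equation}
Moreover, \eqref{two} holds with a uniform constant for all the coefficients in a neighbourhood of $(\rho,A)$ in $\tA$.
\end{thm}

\begin{rem}
\begin{itemize}
\item[(i)] The space $\A$ contains the compactly supported functions of $\mc C^1$ and of $B^{s_p}_{p,1}$, for $1\leq p\leq\infty$. So the theorem applies in $H^s$ for $s>(N+1)/2$, and in $W^{2,p}$ for $p>N-1$. An embedding in $\mc C^1$ would require $s>N/2+1$, or $p>N$. Functions in $\A$ need not be H\"older continuous: $1/\log|x|$, cut off near the origin, is an example.
\item[(ii)] The perturbations need not belong to $\A$. Small compactly supported Lipschitz perturbations are allowed, for instance.
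\item[(iii)] Unique continuation is not assumed. We prove it for $A\in\A$ in subsection \ref{ss:uc}.
\end{itemize}
\end{rem}

The second result is the classification in dimension $N\geq2$. As in \cite{FZ}, we state it for
\begin{equation}\label{omega}
\omega(x)\,\d_t^2u-\Delta u=0\,,\qquad u_{|\d\Omega}=0\,,
\end{equation}
observed on the whole boundary: $\Theta=\emptyset$ and $\Gamma=\d\Omega$. Even smooth densities can trap rays, so a statement without geometric hypotheses has to concern small perturbations or small domains.

\begin{thm}\label{th:class}
Let $N\geq2$, $s\in\R$ and $p,q\in[1,\infty]$. Consider densities $\omega>0$ such that $\omega-1$ belongs to $B^s_{p,q}(\R^N)$ and is supported in a fixed ball centred at the origin.
\begin{itemize}
\item[(i)] Assume that $s>s_p$, or that $s=s_p$ and $q=1$. If $T>{\rm diam}\,\Omega$ and $\|\omega-1\|_{B^s_{p,q}}$ is small enough, then \eqref{two} holds. Without any smallness, \eqref{two} holds for $\Omega=B(x_0,r)$ and $T=3r\sqrt{\omega(x_0)}$, for every $x_0$ and all small $r$.
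\item[(ii)] In all the other cases there are continuous densities $\omega$, smooth outside the origin and with $\|\omega-1\|_{B^s_{p,q}}+\|\omega-1\|_{L^\infty}$ arbitrarily small, for which the estimate
\begin{equation}\label{loss}
E(u)\,\leq\,C\sum_{j=0}^m\int_0^T\!\!\int_{\d\Omega}\bigl|\d_t^j\d_\nu u\bigr|^2\,dS\,dt
\end{equation}
fails for every domain $\Omega\ni0$, every $T>0$ and every $m\in\N$. It fails even for initial data in $\mc C^\infty_c(\Omega\setminus\{0\})$.
\end{itemize}
\end{thm}

Part (ii) covers the Zygmund class $B^1_{\infty,\infty}$, and therefore the log-Lipschitz and log-Zygmund classes and their integral versions. So the positive results of \cite{FZ} do not extend to $N\geq2$ under their original hypotheses, even locally or with a loss.

Finally, for the observation on the whole boundary the geometric hypothesis is exactly the right one, although rays may branch.

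\begin{thm}\label{th:iff}
Let $(\rho,A)$ be in $\A$ and satisfy $(H)$, and let $\Theta=\emptyset$, $\Gamma=\d\Omega$. Then \eqref{obs} holds for all the coefficients in a neighbourhood of $(\rho,A)$ in $\A$ if and only if the GCC holds. Here the GCC means that $\overline\Omega$ contains no geodesic of length $T$ of the metric $\rho A^{-1}$.
\end{thm}

The proof of Theorem \ref{th:main} starts from the a priori bound
\begin{equation}\label{key}
\int_0^T\!\!\int_{\Omega\cap B(x_0,r)}|\nabla_{t,x}u|^2\,dx\,dt\,\leq\,C\,r\,E(u)\qquad\mbox{for all }x_0\mbox{ and }r\,.
\end{equation}
For $N=1$ this is the upper bound given by sidewise energy estimates. We derive it from a Morawetz identity, in the spirit of the Morrey--Campanato estimates of Perthame and Vega \cite{PV}. The error terms are controlled by the same quantity at other centres and radii, so the estimate closes.

Thanks to \eqref{key}, the gradient of the coefficients can be integrated against the energy density, uniformly in the frequency. An a priori bound is used for a similar purpose, for Coulomb potentials, in \cite{AFG}. We then use semiclassical measures, as in \cite{GL,Burq,BDL2}, and the superposition principle \cite{AC}, whose relevance to this problem appears in \cite{BDL1}. Our test operators are compositions with flows tangent to $\d\Omega$, so that no boundary normal coordinates are needed.

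\medbreak
Section \ref{s:tools} gathers the tools. Theorem \ref{th:main} is proved in section \ref{s:proof}, and Theorems \ref{th:class} and \ref{th:iff} in section \ref{s:sharp}. The last two sections contain the consequences for control and some comments.

\section{Tools}\label{s:tools}

From now on $N\geq2$, and $W:=|\nabla\rho|+|\nabla A|$. We fix a reference pair of coefficients in $\A$ satisfying $(H)$. A pair is called \emph{admissible} if its distance in $\tA$ from the reference pair is at most $\veps_0$. The number $\veps_0>0$ will be reduced finitely many times. The constants in $\lesssim$ are uniform over admissible pairs. Functions defined on $\Omega$ are extended by zero.

\subsection{The space $\A$ of the coefficients}\label{ss:A}

The quantity $|\cdot|_\K$ is a dual form of the Choquet integral with respect to the one-dimensional Hausdorff content \cite{Adams}, but we need only elementary facts about it. Notice that $[\,\cdot\,]$ is subadditive, and that a bi-Lipschitz change of variables modifies it by a bounded factor.

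\begin{lemma}\label{l:A}
\begin{itemize}
\item[(i)] One has $\|f\|_{L^{N,1}}\lesssim|f|_\K$, and the elements of $\tA$ are continuous.
\item[(ii)] If $f\in\A$, then $\nabla f$ has a Borel representative such that
\begin{equation}\label{trace}
\int|\nabla f-\nabla g|\,dm\,\leq\,\|f-g\|_\A\,[m]
\end{equation}
for all $g\in\R+\mc C^\infty_c$ and all measures with $[m]<\infty$. Two such representatives agree $m$-almost everywhere.
\item[(iii)] If $f\in B^{s_p}_{p,1}$ is supported in a ball $B_R$, then $f\in\A$ and $\|f\|_\A\leq C_R\|f\|_{B^{s_p}_{p,1}}$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Since $[m]\lesssim\|m\|_{L^{N/(N-1),\infty}}$, the inequality follows by duality. Let $B$ be a ball and $f_B$ the mean of $f$ on $B$. The bound $|f(x)-f_B|\lesssim\int_B|\nabla f(y)|\,|x-y|^{1-N}dy$ gives
\begin{equation}\label{osc}
\|f-f_B\|_{L^\infty(B)}\lesssim\|\nabla f\|_{L^{N,1}(B)}\,,
\end{equation}
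and continuity follows.

(ii) Mollification does not increase $[m]$. Hence $\int|g|\,dm\leq|g|_\K[m]$ for continuous $g$. Choose smooth $f_j$ with $\|f-f_j\|_\A\leq2^{-j}$. Then
\begin{equation}\label{series}
\sum_j\int|\nabla f_{j+1}-\nabla f_j|\,dm<\infty\qquad\mbox{whenever }[m]<\infty\,.
\end{equation}
It is enough to define $\nabla f$ as $\lim\nabla f_j$ where the limit exists, and as $0$ elsewhere. Uniqueness follows from \eqref{trace} with $g=f_j$.

(iii) Let $\Delta_j$, $j\geq-1$, be the Littlewood--Paley blocks. Then $|\Delta_j\nabla f|\leq|\Delta_j\nabla f|*k_j$, where $k_j=2^{jN}k(2^j\cdot)$ and $k\geq0$ is even and rapidly decreasing. Let $[m]\leq1$, with $m$ supported in $B_R$. We have $\|m*k_j\|_{L^1}\lesssim R$ and $\|m*k_j\|_{L^\infty}\lesssim2^{j(N-1)}$. By H\"older's inequality,
$$
\int|\Delta_j\nabla f|\,m\,dx\,\leq\,C_R\,2^{j(N-1)/p}\,\|\Delta_j\nabla f\|_{L^p}\,.
$$
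Summing over $j$ and using \eqref{osc}, we get the bound. Finally, the mollifications of $f$ converge to $f$ in $B^{s_p}_{p,1}$.
\end{proof}

We always use the representative of (ii). Along a ray, $\dot x=A\xi/\rho$ is bounded away from zero and has one-sided limits everywhere. So $[0,T]$ is a finite union of intervals, on each of which some component of $\dot x$ has a fixed sign and stays away from zero. The image $m$ of $dt$ under $x$ therefore has $[m]<\infty$. Consequently the force $\d_xH$ in Definition \ref{d:ray} is integrable, and it does not depend on the representative.

\subsection{Elliptic estimates and the Rellich identity}

We write $\Omega_r=\Omega\cap B(x_0,r)$, the centre $x_0$ being arbitrary.

\begin{lemma}\label{l:ell}
There is $r_0>0$ with the following property, for admissible $A$ and $r\leq r_0$. Let $v\in H^1(\Omega_{2r})$ vanish on $\d\Omega\cap B(x_0,2r)$, and let $f=\dv(A\nabla v)$ be bounded. Then $v\in\mc C^1(\overline{\Omega_r})$ and
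$$
r^{-1}\|v\|_{L^\infty(\Omega_r)}+\|\nabla v\|_{L^\infty(\Omega_r)}+\|\nabla^2v\|_{L^N(\Omega_r)}\,\lesssim\,r^{-1-N/2}\|v\|_{L^2(\Omega_{2r})}+r\,\|f\|_{L^\infty(\Omega_{2r})}\,.
$$
\end{lemma}

\begin{proof}
Call $D$ the right-hand side, and let $B=B(x_0,4r)$. If $r_0$ and $\veps_0$ are small, then $\|\nabla A\|_{L^{N,1}(B)}$ is small. By \eqref{osc}, so is the oscillation of $A$ on $B$. The local boundedness estimate \cite[Chapter 8]{GT} and the $W^{1,2N}$ estimate for nearly constant coefficients \cite{Mey} give
$$
r^{-1}\|v\|_{L^\infty(\Omega_{3r/2})}+r^{-1/2}\|\nabla v\|_{L^{2N}(\Omega_{3r/2})}\lesssim D\,.
$$
Let $\chi$ be a cut-off equal to $1$ on $B(x_0,r)$ and supported in $B(x_0,3r/2)$. Then
$$
F:=\dv\bigl(A\nabla(\chi v)\bigr)=\chi f+2A\nabla\chi\cdot\nabla v+v\dv(A\nabla\chi)
$$
satisfies $\|F\|_{L^{N,1}}\lesssim D$. In this equation we can replace $A$ by $A_B+a$, where $a$ is $A-A_B$ cut off in $B$. The quantity $\|a\|_{L^\infty}+\|\nabla a\|_{L^{N,1}}$ is small.

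Let $Y=\{w\in H^1_0(\Omega):\nabla^2w\in L^{N,1}(\Omega)\}$, which embeds in $\mc C^1(\overline\Omega)$. By the Calder\'on--Zygmund estimates and real interpolation, $\dv(A_B\nabla\,\cdot\,)$ is an isomorphism from $Y$ onto $L^{N,1}(\Omega)$. The operator $\dv(a\nabla\,\cdot\,)$ has small norm between the same spaces. A Neumann series and uniqueness in $H^1_0$ give $\|\chi v\|_Y\lesssim D$.
\end{proof}

Let $L=-\rho^{-1}\dv(A\nabla\,\cdot\,)$ with Dirichlet conditions, and let $(\phi_j)$ be a real orthonormal basis of $L^2(\Omega,\rho\,dx)$ with $L\phi_j=\lambda_j^2\phi_j$. The $\phi_j$ are bounded, so they belong to $\mc C^1(\overline\Omega)\cap W^{2,N}(\Omega)$. Solutions of $(W\!E)$ have the form
$$
u=\sum_{j,\pm}c_j^\pm\,e^{\pm i\lambda_jt}\,\phi_j\,,\qquad E(u)=\sum_{j,\pm}\lambda_j^2\,|c_j^\pm|^2\,.
$$
We compute with finite sums and conclude by density.

Let $v\in\mc C^1(\overline\Omega)\cap H^2(\Omega)$ vanish on $\d\Omega$, and let $X\in\mc C(\overline\Omega)\cap H^1(\Omega)$ be a real vector field. Integration by parts gives the Rellich identity
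\begin{equation}\label{rellich}
\begin{aligned}
\int_{\d\Omega}(X\cdot\nu)(A\nu\cdot\nu)|\d_\nu v|^2\,=\;&\,2\Re\int_\Omega\dv(A\nabla v)\,X\cdot\nabla\bar v+2\Re\int_\Omega A_{ij}\,\d_jv\,\d_iX_k\,\d_k\bar v\\
&-\int_\Omega\bigl((\dv X)A+X\cdot\nabla A\bigr)\nabla v\cdot\nabla\bar v\,.
\end{aligned}
\end{equation}
Ellipticity plays no role here. So \eqref{rellich} also holds on $\R\times\Omega$, for $v$ compactly supported in time, with $A$ replaced by $G:={\rm diag}(-\rho,A)$.

\subsection{Semiclassical measures and superposition}\label{ss:meas}

We write $D=-i\d$. Let $h_k\to0$, and let $(u_k)$ be bounded in $L^2(]0,T[\times\R^N)$. After extraction of a subsequence, there is a finite measure $\mu^0\geq0$ on $]0,T[\times\R^{2N}$ such that
$$
\bigl\langle c(t,x,h_kD_x)u_k,u_k\bigr\rangle\longrightarrow\int c\,d\mu^0\qquad\mbox{for all }c\in\mc C^\infty_c\,.
$$
See \cite{GL,Zw}. We shall also use the superposition principle, in the following form.

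\begin{prop}[{\cite[Theorem 3.4]{AC}}]\label{p:sup}
Let $(m_t)_{0<t<T}$ be probability measures on $\R^d$, and let $F$ be a Borel vector field with $\int_0^T\!\int|F|\,dm_t\,dt<\infty$. Assume that $\d_tm_t+\dv(Fm_t)=0$ in the sense of distributions. Then there is a probability measure $\Pi$ on $\mc C([0,T];\R^d)$, carried by the absolutely continuous solutions of $\dot y=F(y)$, such that $y(t)$ has law $m_t$ for almost every $t$.
\end{prop}

\section{Proof of the results}\label{s:proof}

\subsection{Non-concentration of the energy}

For $\lambda\geq1$ set $h=1/\lambda$ and $e(v)=|\nabla v|^2+\lambda^2|v|^2$. We first consider balls larger than the wavelength.

\begin{lemma}\label{l:mor}
Let $v\in\mc C^1(\overline\Omega)\cap H^2(\Omega)$ vanish on $\d\Omega$. Put
$$
f=\dv(A\nabla v)+\lambda^2\rho v\,,\qquad Q=\int(1+W)\,e(v)\,dx+\|f\|_{L^2}^2\,.
$$
Then $\|\d_\nu v\|^2_{L^2(\d\Omega)}\lesssim Q$ and, for all $x_0$ and all $r\geq h$,
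\begin{equation}\label{mor}
\frac1r\int_{B(x_0,r)}e(v)\,dx\,\lesssim\,Q+\frac{h^2}{r^2}\,[e(v)]\,.
\end{equation}
\end{lemma}

\begin{proof}
We may take $v$ real. We combine \eqref{rellich} with the equation tested against $\psi v$, where $\psi$ is a scalar function. This gives
\begin{equation}\label{id}
\begin{aligned}
&\int2A_{ij}\,\d_jv\,\d_iX_k\,\d_kv+(\dv X-\psi)\bigl(\lambda^2\rho v^2-A\nabla v\cdot\nabla v\bigr)\\
&\qquad=\int_{\d\Omega}(X\cdot\nu)(A\nu\cdot\nu)|\d_\nu v|^2+\int(X\cdot\nabla A)\nabla v\cdot\nabla v-\lambda^2(X\cdot\nabla\rho)v^2\\
&\qquad\qquad-\int f\,(2X\cdot\nabla v+\psi v)-\int v\,A\nabla v\cdot\nabla\psi\,.
\end{aligned}
\end{equation}
The first assertion follows by taking $\psi=0$ and for $X$ a smooth extension of $\nu$.

For the second one we build the multiplier from the rough matrix itself:
$$
y=x-x_0\,,\qquad \ell=\bigl(r^2+A(x)^{-1}y\cdot y\bigr)^{1/2}\,,\qquad X=\frac y\ell\,,\qquad\psi=\frac{N-1}{\ell}\,.
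$$
Then $|X|\lesssim1$, $\psi\lesssim\lambda$ and $\nabla\ell=A^{-1}y/\ell+O(W\ell)$. It follows that
$$
\dv X-\psi=\frac{r^2}{\ell^3}+O(W)\,,\qquad A_{ij}\,\d_jv\,\d_iX_k\,\d_kv=\frac{A\nabla v\cdot\nabla v}{\ell}-\frac{(y\cdot\nabla v)^2}{\ell^3}+O\bigl(W|\nabla v|^2\bigr)\,.
$$
By the Cauchy--Schwarz inequality, $(y\cdot\nabla v)^2\leq(\ell^2-r^2)\,A\nabla v\cdot\nabla v$. So the left-hand side of \eqref{id} is at least
$$
\int\frac{r^2}{\ell^3}\,\bigl(A\nabla v\cdot\nabla v+\lambda^2\rho v^2\bigr)-C\,Q\,.
$$
All the terms on the right, except the last, are $O(Q)$. In the last one, $A\nabla\psi=-(N-1)y/\ell^3+O(W/r)$, and $\dv(y/\ell^3)=O(\ell^{-3}+Wr^{-2})$. After an integration by parts, this term is bounded by
$$
C\,Q+C\,h^2\int\ell^{-3}\,e(v)\,\lesssim\,Q+h^2r^{-2}\,[e(v)]\,,
$$
as one sees by summing over dyadic annuli.
\end{proof}

Let $\mc V_\lambda$ be the span of the $\phi_j$ with $|\lambda_j-\lambda|\leq1$. Define
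$$
e^*(v)(x)=\sup_{B(x,h)}e(v)\,,\qquad e^\sharp(v)(x)=e^*(v)(x)+\|\nabla^2v\|^2_{L^N(\Omega\cap B(x,h))}\,.
$$

\begin{prop}\label{p:cluster}
For admissible coefficients, $\lambda\geq1$ and $v\in\mc V_\lambda$, one has
$$
[e^\sharp(v)]+\|\d_\nu v\|^2_{L^2(\d\Omega)}\,\lesssim\,\lambda^2\,\|v\|^2_{L^2}\,.
$$
\end{prop}

\begin{proof}
Let $M$ be the supremum of $[e^*(v)]$ over the $v\in\mc V_\lambda$ with $\lambda\|v\|_{L^2}\leq1$. It is finite, because $\mc V_\lambda$ is a finite dimensional subspace of $\mc C^1(\overline\Omega)$. For such $v$ we have $\int e(v)+\|f\|_{L^2}^2\lesssim1$.

Given $\delta>0$, approximate the reference pair by smooth coefficients and take $\veps_0\leq\delta$. Then $W\leq C_\delta+W'$ with $|W'|_\K\lesssim\delta$. Therefore
\begin{equation}\label{Q}
Q\,\lesssim\,C_\delta+\delta M\,.
\end{equation}

Apply Lemma \ref{l:ell} on balls of radius $\eta h$, with $\eta$ small. We get
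$$
e^*(v)(x)\,\leq\,C_\eta\,h^{-N}\int_{B(x,2h)}e(v)\,+\,C\eta^2\sup_{B(x,2h)}e(h^2Lv)\,.
$$
The operator $h^2L$ is uniformly bounded on $\mc V_\lambda$, and the last supremum is at most a sum of $O(1)$ translates of $e^*(h^2Lv)$. So the last term contributes $O(\eta^2M)$ to $[e^*(v)]$. We fix $\eta$ so as to absorb it. Since $N\geq 2$, the remaining term gives, for every $K\geq1$,
$$
M\,\lesssim\,\sup_{v,\;x_0,\;r\geq h}\frac1r\int_{B(x_0,r)}e(v)\,\leq\,K\sup_{v,\;x_0,\;r\geq Kh}\frac1r\int_{B(x_0,r)}e(v)\,.
$$
By \eqref{mor} and \eqref{Q}, we infer
$$
M\,\leq\,C\,\bigl(K\,C_\delta+K\delta M+M/K\bigr)\,.
$$
We choose first $K$ large and then $\delta$ small, and we obtain $M\lesssim1$ and $Q\lesssim1$. The boundary estimate follows from Lemma \ref{l:mor}. Finally, Lemma \ref{l:ell} bounds $\|\nabla^2v\|^2_{L^N(\Omega\cap B(x,h))}$ by a constant times the supremum of $e(v)+e(h^2Lv)$ on $B(x,2h)$.
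\end{proof}

We now return to waves. For $0<h\leq1/16$, an \emph{$h$-wave} is a solution of the form
$$
u=\sum_{|h\lambda_j-1|\leq\sqrt h}c_j\,e^{-i\lambda_jt}\,\phi_j\,,\qquad\sum|c_j|^2=1\,.
$$
For such $u$ and for $\gamma\in\N^{1+N}$, we denote by $u^\gamma$ the function $(hD_{t,x})^\gamma u$, computed in $\Omega$ and then extended by zero. We set
$$
a_i(x)=\sum_{|\gamma|\leq i}\|u^\gamma(\cdot,x)\|_{L^2(0,T)}\quad(i=1,2)\,,\qquad a_1^*(x)=\sup_{B(x,C_0h)}a_1\,,
$$
where $C_0$ is any fixed constant.

\begin{coroll}\label{c:key}
For admissible coefficients and any interval $I$, every solution satisfies
\begin{equation}\label{adm}
\Bigl[\int_I|\nabla_{t,x}u|^2\,dt\Bigr]+\int_I\int_{\d\Omega}|\d_\nu u|^2\,dS\,dt\,\lesssim\,(1+|I|)\,E(u)\,.
\end{equation}
Moreover, every $h$-wave satisfies
\begin{equation}\label{a12}
\|a_2\|_{L^2}+[a_1^*\,a_2]\,\lesssim\,1\,.
\end{equation}
\end{coroll}

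\begin{proof}
We may assume $|I|=1$. Take a Schwartz function $\chi$ with $\chi\geq1$ on $I$ and ${\rm supp}\,\widehat\chi\subset[-1,1]$. The Fourier transform in time of $\chi\,\d_t^iu$, evaluated at $\tau$, belongs to $\mc V_\lambda$ with $\lambda=\max(1,|\tau|)$. We apply Proposition \ref{p:cluster} and integrate in $\tau$. Plancherel's theorem gives \eqref{adm}.

For an $h$-wave only $|\tau|\sim1/h$ occurs. The same argument and Minkowski's inequality show that
$$
g(x):=\sup_{B(x,h)}a_1^2+h^{-2}\|a_2\|^2_{L^N(B(x,h))}
$$
satisfies $[g]\lesssim1$. For $r\geq h$, this and H\"older's inequality give $\int_{B(x_0,r)}\bigl((a_1^*)^2+a_2^2\bigr)\lesssim r$. It also gives $a_1^*\lesssim h^{(1-N)/2}$ and $\|a_2\|_{L^N(B(x_0,h))}\lesssim h^{(3-N)/2}$. Hence, for $r<h$,
$$
\int_{B(x_0,r)}a_1^*\,a_2\,\lesssim\,r^{N-1}\,h^{2-N}\,\leq\,r\,.\qedhere
$$
\end{proof}

Estimate \eqref{adm} contains \eqref{key} and the upper bound in \eqref{two}. It also defines $\d_\nu u$ for all the solutions of finite energy.

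\subsection{Propagation along rays}\label{ss:prop}

The next statement says that high frequency waves are superpositions of rays. It also identifies the boundary observation with the mean impulse given by the wall.

\begin{prop}\label{p:rays}
Let $(\rho_k,A_k)$ converge in $\tA$ to the reference pair $(\rho,A)$. Let $h_k\to0$, and let $u_k$ be an $h_k$-wave for $(\rho_k,A_k)$. After extraction of a subsequence, there is a probability measure $\Pi$ on the rays of $(\rho,A)$ such that, for all $\vphi\in\mc C^\infty_c(]0,T[\times\R^N)$,
\begin{align}
\int_0^T\!\!\int_\Omega\vphi\,\rho_k\,|u_k|^2\,dx\,dt&\longrightarrow\int\!\!\int_0^T\vphi\bigl(t,x(t)\bigr)\,dt\,d\Pi\,,\label{lim1}\\
\int_0^T\!\!\int_{\d\Omega}\vphi\,(A_k\nu\cdot\nu)\,|h_k\d_\nu u_k|^2\,dS\,dt&\longrightarrow2\int\!\!\int_0^T\vphi\bigl(t,x(t)\bigr)\,d\kappa(t)\,d\Pi\,.\label{lim2}
\end{align}
\end{prop}

We drop the index $k$ from $u$ and $h$. We write $P_G=\dv_{t,x}(G\nabla_{t,x}\,\cdot\,)$, so that $P_{G_k}u=0$ in $\R\times\Omega$. We also set
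$$
\eta=(-1,\xi)\,,\qquad\LL=\d_t+\d_\xi H\cdot\d_x-\d_xH\cdot\d_\xi\,.
$$
On the set $\{H=1\}=\{G\eta\cdot\eta=0\}$ one has
\begin{equation}\label{Hp}
2\rho\,\LL b=2\,G\eta\cdot\nabla_{t,x}b-\nabla_x(G\eta\cdot\eta)\cdot\nabla_\xi b\,.
\end{equation}

\paragraph{\emph{Step 1: the measure.}}
Let $\mu^0$ be a semiclassical measure of the sequence, and let $\mu=\rho\,\mu^0$. Notice that $hD_tu+u\to0$ in the semiclassical space $H^1_h$, and that $h\d_\nu u$ is bounded in $L^2(]0,T[\times\d\Omega)$ by \eqref{adm}.

Test the equation against $h^2c(t,x,hD_x)u$, with $c\in\mc C^\infty_c$. A bounded family in $H^1_h$ has traces of size $O(h^{-1/2})$, so the boundary term is $O(h^{1/2})$. Since $G$ is continuous and $G_k\to G$ uniformly, the limit is $(G\eta\cdot\eta)\mu^0=0$. Hence $\mu$ is carried by $\{x\in\overline\Omega,\;H=1\}$.

Let $V,V'\in\mc C^\infty_c(\R^N;\R^N)$, with flows $\Phi_s,\Phi'_s$, and let $\beta\in\mc C_c(]0,T[\times\R^N)$. We claim that, for $|\gamma|\leq2$ and $|\gamma'|\leq1$,
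\begin{equation}\label{M}
\iint\beta\;(u^\gamma\circ\Phi_h)\;\overline{(u^{\gamma'}\circ\Phi'_h)}\,dx\,dt\longrightarrow\int\beta\,e^{i(V-V')\cdot\xi}\,\eta^{\gamma+\gamma'}\,d\mu^0\,.
\end{equation}
Both factors are bounded in $L^2$ by \eqref{a12}. So we may assume that $\beta$ is smooth, and also that $\gamma,\gamma'$ contain only space derivatives.

By \eqref{a12} again, $u^{\gamma'}$ is bounded in $L^2_tH^1_h(\Omega)$, hence in $L^2_tH^{1/4}_h(\R^N)$. Let $\chi$ be a cut-off equal to $1$ near $0$. Up to an error $O(R^{-1/4})$, we can replace $u^{\gamma'}$ by $(hD)^{\gamma'}\chi(hD/R)u$. Then $u^\gamma$ is tested against a bounded family in $L^2_tH^2_h$. Green's formula moves the derivatives off $u$, with a boundary term $O(h^{1/2})$. We replace $u$ by $\chi(hD/R')u$, with $R'$ large, and we move the derivatives back. Now both factors are semiclassical operators applied to $u$, because $w\mapsto(c(hD)w)\circ\Phi_h$ has symbol $e^{iV\cdot\xi}c(\xi)+O(h)$. This proves \eqref{M}.

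In particular $\mu=dt\otimes\mu_t$, where the $\mu_t$ are probability measures. By \eqref{a12}, the $x$-marginal $m$ of $\mu$ has $[m]<\infty$. So \eqref{trace} applies to it, and $W\in L^1(\mu)$.

\paragraph{\emph{Step 2: commutators.}}
A \emph{test symbol} is a finite sum
$$
b=\sum_l\beta_l(t,x)\,e^{iV_l(x)\cdot\xi}\,,
$$
where $\beta_l\in\mc C^\infty_c(]0,T[\times\R^N)$ and the fields $V_l\in\mc C^\infty_c$ are tangent to $\d\Omega$. We associate with it the operator $Bu=\sum_l\beta_l\;u\circ\Phi^l_h$. The flows preserve $\Omega$, so $Bu$ vanishes on $\d\Omega$.

Let $v$ be a finite sum of terms $\beta'\,u^{\gamma'}\circ\Phi'_h$ with $|\gamma'|\leq1$. The coefficients $\beta'$ may depend on $h$, provided they converge uniformly. Let $c$ be the corresponding sum of the limits of $\beta'e^{iV'\cdot\xi}\eta^{\gamma'}$. We claim that
\begin{equation}\label{comm}
\int_0^T\!\!\int_\Omega h\,P_{G_k}(Bu)\;\bar v\,dx\,dt\longrightarrow2i\int(\LL b)\,\bar c\,d\mu\,.
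\end{equation}

It is enough to treat $b=\beta e^{iV\cdot\xi}$. In $\Omega$ we have $P_{G_k}(Bu)=[P_{G_k},B]u$, which is linear in $G_k$. Write $G_k=G'+g$, where $G'$ is smooth and fixed, and $\|g\|_\A\leq\delta$ for large $k$.

Since $D\Phi_h=\Id+h\,DV+O(h^2)$, the function $h[P_{G'},B]u$ is a sum of terms $\beta_{\gamma,h}\,u^\gamma\circ\Phi_h$ with $|\gamma|\leq2$. Its coefficients converge uniformly, and the limiting symbol is
$$
e^{iV\cdot\xi}\Bigl(2i\,G'\eta\cdot\nabla_{t,x}\beta-2\beta\,G'\eta\cdot\nabla_{t,x}(V\cdot\xi)+\beta\,V\cdot\nabla_x(G'\eta\cdot\eta)\Bigr)\,.
$$
This is $i$ times the right-hand side of \eqref{Hp}, with $G'$ in place of $G$. By \eqref{M} and \eqref{trace}, its contribution converges to the right-hand side of \eqref{comm}, up to $O(\delta)$.

For the rough part, the chain rule gives
$$
\bigl|h[P_g,B]u\bigr|\,\lesssim\,\Bigl(\frac{|g\circ\Phi_h-g|}{h}+\|g\|_{L^\infty}+|\nabla g|+|\nabla g|\circ\Phi_h\Bigr)\sum_{|\gamma|\leq2}|u^\gamma|\circ\Phi_h\,.
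$$
Moreover $h^{-1}|g\circ\Phi_h-g|\lesssim\int_0^1|\nabla g|\circ\Phi_{sh}\,ds$. We multiply by $|v|$ and use the Cauchy--Schwarz inequality in time. Then the bracket is integrated against $(a_1^*a_2)\circ\Phi_h$. By \eqref{a12} and the definition of $|\cdot|_\K$, the result is $O(\|g\|_\A)=O(\delta)$. As $\delta$ is arbitrary, \eqref{comm} follows.

\paragraph{\emph{Step 3: two identities.}}
Take $v=u$ in \eqref{comm}. The left-hand side vanishes by Green's formula, so
\begin{equation}\label{T}
\int\LL b\,d\mu=0\qquad\mbox{for every test symbol }b\,.
\end{equation}
Next let $X(t,x)\in\R^N$ be a smooth field. Apply the space-time form of \eqref{rellich} to $hBu$, with the field $(0,X)$. By \eqref{comm} with $v=hX\cdot\nabla(Bu)$, the source term tends to $2\int(X\cdot\xi)\,\LL|b|^2\,d\mu$. By \eqref{M} and \eqref{Hp}, the other interior terms tend to $2\int|b|^2\,\LL(X\cdot\xi)\,d\mu$; the term containing $\nabla G_k$ is treated by the same splitting as above. Thus
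\begin{equation}\label{R}
\int_0^T\!\!\int_{\d\Omega}(X\cdot\nu)(A_k\nu\cdot\nu)\,|h\d_\nu(Bu)|^2\,dS\,dt\longrightarrow2\int\LL\bigl(|b|^2\,X\cdot\xi\bigr)\,d\mu\,.
\end{equation}
If $X$ has compact support in $]0,T[\times\R^N$, we can take $Bu=u$ and $b=1$ on that support.

Let $d$ be the signed distance to $\d\Omega$, positive in $\Omega$. Set $n=-\theta(d)\nabla d$, where $\theta$ is smooth and supported near $0$, with $\theta(0)=1$ and $0\leq\theta<1$ elsewhere. So $n=\nu$ on $\d\Omega$. Define
$$
\sigma(x,\xi)=A(x)\xi\cdot n(x)\,,\qquad Z(x)=\Id-n(x)\otimes n(x)\,.
$$
The matrix $Z$ is invertible in $\Omega$, and on $\d\Omega$ it is the tangential projection.

Use \eqref{R} with $b=1$ and $X=\veps\,\chi(d/\veps)\,Y$, where $Y\in\mc C^\infty_c(]0,T[\times\R^N;\R^N)$, $\chi\in\mc C^\infty_c(\R)$, $\chi(0)=0$ and $\chi'(0)=1$. The left-hand side is zero. Letting $\veps\to0$, we find
$$
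\int_{\{x\in\d\Omega\}}\sigma\;(Y\cdot\xi)\,d\mu^0=0\,.
$$
This extends to continuous $Y$, in particular to $Y=\vphi(t)An$. Hence $\sigma=0$ $\mu$-almost everywhere over $\d\Omega$. In other words, $\mu_t$ is carried for almost every $t$ by
$$
\Sigma=\bigl\{(x,\xi)\;:\;x\in\overline\Omega\,,\quad H=1\,,\quad\sigma=0\,\mbox{ if }x\in\d\Omega\bigr\}\,.
$$
The map $\pi(x,\xi)=(x,\zeta):=(x,Z(x)\xi)$ is injective on $\Sigma$, and its inverse is Borel.

\paragraph{\emph{Step 4: the curves.}}
For $y\in\R^N$, the field $Z(x)y$ is tangent to $\d\Omega$. So $\beta(t,x)e^{iy\cdot\zeta}$ is a test symbol, after cutting off the field far from $\Omega$. By Fourier inversion, \eqref{T} holds for all $b=f(t,x,\zeta)$ with $f\in\mc C^\infty_c$. This is a continuity equation for $\pi_*\mu_t$. Its vector field $\bigl(\d_\xi H,\LL(Z\xi)\bigr)\circ\pi^{-1}$ is integrable.

Let $\Pi$ be given by Proposition \ref{p:sup}; then \eqref{lim1} holds. For $\Pi$-almost every curve, $(x,\xi)=\pi^{-1}(x,\zeta)$ is defined and lies in $\Sigma$ for almost every $t$, and
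$$
\dot x=\d_\xi H\,,\qquad\dot\zeta=\LL(Z\xi)\,,\qquad W\circ x\in L^1(0,T)\,.
$$
By \eqref{series}, applied to the $x$-marginal of $\mu$, we may also assume that $\rho\circ x$ and $A\circ x$ are absolutely continuous and obey the chain rule.

Fix such a curve, and let $J=\{t:x(t)\in\d\Omega\}$. Outside $J$, the function $\xi=Z^{-1}\zeta$ is locally absolutely continuous, with $\dot\xi=-\d_xH$ and $\dot\sigma=\LL\sigma$. On $J$ we have $\sigma=0$ almost everywhere. Since $\xi-\zeta$ is a multiple of $n$ and $H=1$,
$$
\sigma^2=S(x,\zeta):=(An\cdot n)(\rho-A\zeta\cdot\zeta)+(A\zeta\cdot n)^2\,.
$$
The function $S$ is continuous along the curve.

Let $t_0\in J$ be a time where $S>0$. Near $t_0$ the set $J$ is negligible. If it contained two points there, its complement would have a component with both endpoints in $J$, on which $\sigma$ does not vanish. But $\frac{d}{dt}\,d(x(t))=-\sigma/(\theta\rho)$, so $d\circ x$ would be strictly monotone on this component and zero at its endpoints. This is impossible. So $t_0$ is isolated in $J$, and $\sigma$ jumps there from $\sqrt S$ to $-\sqrt S$. Call $t_i$ the times of this kind in $]0,T[\,$.

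For $\veps>0$, the function $\sigma_\veps={\rm sign}(\sigma)\,(|\sigma|-\veps)_+$ is then absolutely continuous apart from finitely many jumps, and
$$
d\sigma_\veps=\mathbf 1_{\{|\sigma|>\veps\}}\,\LL\sigma\,dt-2\sum_i\bigl(\sqrt{S(t_i)}-\veps\bigr)_+\,\delta_{t_i}\,.
$$
Integrating, we see that the sum of the jumps is at most $C+\int_0^T|\LL\sigma|\,dt$. We let $\veps\to0$, recalling that $\dot\sigma=0$ almost everywhere on $\{\sigma=0\}\setminus J$. We obtain $\sigma\in BV$ and
$$
d\sigma=(1-\mathbf 1_J)\,\LL\sigma\,dt-2\sum_i\sqrt{S(t_i)}\;\delta_{t_i}\,.
$$
Near $J$ one has $\xi=\zeta+n\,(\sigma-A\zeta\cdot n)/(An\cdot n)$, so $\xi\in BV$. The measure $d\xi+\d_xH\,dt$ is carried by $J$. It is annihilated by $Z(x)$, because of the equation for $\zeta$. Hence it equals $-\nu\,d\kappa$ for a signed measure $\kappa$. Comparing with the formula for $d\sigma$, we find
\begin{equation}\label{kappa}
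(A\nu\cdot\nu)\,d\kappa=\mathbf 1_J\,\LL\sigma\,dt+2\sum_i\sqrt{S(t_i)}\;\delta_{t_i}\,.
\end{equation}
The total variation of $\kappa$ is at most $C\bigl(1+\int_0^TW(x(t))\,dt\bigr)$, which is $\Pi$-integrable.

\paragraph{\emph{Step 5: the sign of the impulse.}}
Let $f(t,x,\zeta)$ be smooth and compactly supported in $0<t<T$. Integrate the derivative of $f\;n\cdot\xi$ along each curve, and then with respect to $\Pi$. This gives
\begin{equation}\label{imp}
\int\LL\bigl(f\;n\cdot\xi\bigr)\,d\mu=\int\!\!\int_0^Tf\bigl(t,x(t),\zeta(t)\bigr)\,d\kappa(t)\,d\Pi\,.
\end{equation}
With $f=\vphi$, and with $b=1$, $X=\vphi\,n$ in \eqref{R}, we get \eqref{lim2}.

Now take $X=n$ in \eqref{R}. It shows that \eqref{imp} is nonnegative when $f=|b|^2$ and $b=\sum_l\beta_l(t,x)e^{iy_l\cdot\zeta}$. By uniform approximation on compact sets, the right-hand side of \eqref{imp} defines a nonnegative measure in the variables $(t,x,\zeta)$. We restrict this measure to $\{S=0\}$. By \eqref{kappa} the atoms do not contribute, and the restriction is the image under $\pi$ of $\mathbf 1_{\{x\in\d\Omega\}}(A\nu\cdot\nu)^{-1}(\LL\sigma)\,\mu$.

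As $\pi$ is injective on $\Sigma$, it follows that $\LL\sigma\geq0$ $\mu$-almost everywhere over $\d\Omega$. By \eqref{kappa}, $\kappa\geq0$ for $\Pi$-almost every curve. These curves are therefore rays, and Proposition \ref{p:rays} is proved.\qed

\subsection{Unique continuation}\label{ss:uc}

The classical unique continuation theorem for elliptic equations requires Lipschitz coefficients. To treat the low frequencies we extend it to $\A$. We use a Carleman estimate whose weight is convexified where $\nabla A$ is large, a device also found in \cite{KT}.

\begin{prop}\label{p:uc}
Let $A\in\A$ satisfy $(H)$. Let $v\in H^1_{loc}(U)$ solve $\dv(A\nabla v)+Vv=0$ in a connected open set $U$, with $V$ real and bounded. If $v$ vanishes on a nonempty open set, then $v\equiv0$.
\end{prop}

\begin{proof}
We may take $v$ real. It is of class $\mc C^1$, by Lemma \ref{l:ell} with a large ball in place of $\Omega$. It suffices to show that, if $v=0$ on $B(0,R)\Subset U$, then $v=0$ on a larger concentric ball. Set
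$$
r=|x|\,,\qquad\alpha=A\nabla r\cdot\nabla r\,,\qquad\beta(r)=1+\mathop{\rm ess\,sup}_{|x|=r}|\nabla A|\,,\qquad\beta_\tau(r)=\tau\int_{r-1/\tau}^{r+1/\tau}\beta\,.
$$
If $m\geq0$ has integral at most $1$ on every sphere $\{|x|=r\}$, then $[m]\leq2$. Hence $\beta$ is locally integrable. In particular $\beta_\tau=o(\tau)$ as $\tau\to\infty$, uniformly near $R$.

Let $K$ be a large constant. Choose $\delta>0$ so small that $B(0,R+4\delta)\Subset U$ and $K\int_{R-\delta}^{R+4\delta}\beta_\tau\leq1$ for large $\tau$. On this interval define
$$
w(r)=\exp\Bigl(K\int_R^r\beta_\tau\Bigr)\in[1/3,3]\,,\qquad g=\tau/w\,,\qquad\Psi(r)=\int_R^rg\,.
$$
Let $z=e^{-\Psi}\chi v$, where $\chi(r)$ equals $1$ for $r\leq R+2\delta$ and $0$ for $r\geq R+3\delta$. Writing $z'=A\nabla r\cdot\nabla z$, we have
$$
\dv(A\nabla z)+2gz'+\bigl(g^2-K\beta_\tau g\bigr)\alpha z=O\bigl(\tau\beta|z|\bigr)+F\,,\qquad\|F\|_{L^2}\leq C_\delta\,e^{-\Psi(R+\delta)}\,.
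$$
Multiply by $2wz'$ and use \eqref{rellich} with $X=wA\nabla r$. Since $\d_rw=K\beta_\tau w$ and $\d_r(g^2w)=-K\beta_\tau g^2w$, we obtain
$$
\begin{aligned}
\int w\Bigl(K\beta_\tau\bigl(\alpha A\nabla z\cdot\nabla z+\alpha^2g^2z^2-2\alpha gzz'\bigr)&+(4g-2K\beta_\tau)\,z'^2\Bigr)\\
&\leq\,C\int\beta\,\bigl(|\nabla z|^2+\tau^2z^2\bigr)+\|F\|^2_{L^2}\,.
\end{aligned}
$$
Here $|2\alpha gzz'|\leq\frac12\alpha^2g^2z^2+2z'^2$, and $g\geq K\beta_\tau$ for large $\tau$. So the left-hand side is at least $cK\int\beta_\tau(|\nabla z|^2+\tau^2z^2)$. The constants $c$ and $C$ do not depend on $K$, $\delta$ or $\tau$. Set $\mc E(r)=\int_{|x|=r}e^{-2\Psi}(|\nabla v|^2+\tau^2v^2)\,dS$. We have shown that
$$
cK\int_R^{R+\delta}\beta_\tau\,\mc E\,dr\,\leq\,C\int_R^{R+\delta}\beta\,\mc E\,dr+O\bigl(\tau^3e^{-2\Psi(R+\delta)}\bigr)\,.
$$

Local boundedness and Lemma \ref{l:ell}, on balls of radius comparable to $1/\tau$, give $\mc E(r)\leq C\tau\int_{r-1/\tau}^{r+1/\tau}\mc E$. So we can replace $\beta$ by $\beta_\tau$ on the right-hand side, and absorb that term by fixing $K$ large. It follows that
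$$
\int_{|x|<R+\delta/2}v^2\,dx\,=\,O\bigl(\tau^3e^{-\tau\delta/3}\bigr)\,.
$$
We conclude by letting $\tau\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}

Only the lower bound in \eqref{two} remains. The passage from frequency localized waves to all solutions is a variant of the arguments of \cite{Leb,BDL3}. The last step is the compactness and uniqueness argument of \cite{BLR}.

Let $\mc Cu(t)=\bigl(\d_tu_{|\Theta},\d_\nu u_{|\Gamma}\bigr)\in L^2(\Theta)\times L^2(\Gamma)$, and let $\vphi(t)=\bigl(t(T-t)\bigr)_+$.

\paragraph{\emph{Step 1: localized waves.}}
There is $c>0$ such that, if $\veps_0$ and $h$ are small enough, every $h$-wave satisfies
\begin{equation}\label{hf}
\int\vphi(t)\,\|\mc Cu(t)\|^2\,dt\,\geq\,c\,E(u)\,.
\end{equation}
Otherwise we find a sequence as in Proposition \ref{p:rays} with $h_k^2\int\vphi\,\|\mc Cu_k\|^2\,dt\to0$. By \eqref{lim1} and \eqref{lim2}, $\Pi$-almost every ray spends no time in $\Theta$ and receives no impulse on $\Gamma$. Since $\Theta$ is relatively open, such a ray never meets $\Theta$. This contradicts the GCC. By conjugation, \eqref{hf} also holds with the opposite sign of the frequencies.

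\paragraph{\emph{Step 2: summation.}}
Take a real even $\chi\in\mc C^\infty_c(]-1,1[)$ with $\int\chi^2=1$. For $\ell\geq1$ and $s\in\R$, put $u_s=\chi(D_t/\ell-s)u$. Then $E(u)=\int E(u_s)\,ds$. Expanding in eigenfunctions, we also find
$$
\int\|\mc Cu_s(t)\|^2\,ds=\int k(t')\,\bigl\|\mc Cu(t+t'/\ell)\bigr\|^2\,dt'\,,\qquad k=\frac{|\widehat\chi|^2}{2\pi}\,,\qquad\int k=1\,.
$$
The function $\vphi$ is Lipschitz with compact support. So \eqref{adm} gives
$$
\iint\vphi\,\|\mc Cu_s\|^2\,dt\,ds\,\leq\,\int\vphi\,\|\mc Cu\|^2\,dt+\frac C\ell\,E(u)\,.
$$
For $|s|\geq s_0(\ell)$, estimate \eqref{hf} applies to $u_s$, with $h=1/(|s|\ell)$. The other values of $s$ involve only bounded frequencies. We fix $\ell$ large and absorb the term $CE(u)/\ell$. We can also absorb $\int_{T'}^T\vphi\,\|\mc Cu\|^2dt\lesssim(T-T')E(u)$, for some $T'<T$. Thus, uniformly over admissible pairs,
\begin{equation}\label{weak}
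E(u)\,\lesssim\,\mc O_{T'}(u)+\|u(0)\|^2_{L^2}+\|\rho\,\d_tu(0)\|^2_{H^{-1}}\,.
\end{equation}

\paragraph{\emph{Step 3: removing the compact terms.}}
For the reference pair and $T'\leq t\leq T$, let $\mc N_t$ be the space of the solutions with $\mc O_t(u)=0$. By \eqref{weak} these spaces are finite dimensional. They decrease with $t$, so $\mc N_{t_1}=\mc N_{t_2}$ for some $t_1<t_2$. This space is invariant under small forward time shifts, and therefore under all forward shifts.

If it is not trivial, it contains a solution $e^{\pm i\lambda t}\phi(x)$, where $\phi\neq0$ is an eigenfunction. Then $\phi=0$ on $\Theta$ and $\d_\nu\phi=0$ on $\Gamma$. If $\Theta=\emptyset$, we extend $\phi$ by zero across $\Gamma$, and it remains a solution. In both cases Proposition \ref{p:uc} gives $\phi=0$. Hence $\mc N_T=\{0\}$.

Suppose now that the theorem is false. Then there are coefficients $(\rho_k,A_k)\to(\rho,A)$ in $\tA$ and solutions $u_k$ with $E(u_k)=1$ and $\mc O_T(u_k)\to0$. A subsequence converges weakly to a solution $u$ of the limit problem. By \eqref{weak} and compactness, $u\neq0$. The normal derivatives pass to the limit through Green's formula, so $u\in\mc N_T$. This contradiction proves Theorem \ref{th:main}.\qed

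\section{Sharpness of the results}\label{s:sharp}

\subsection{The regularity threshold}

We prove here Theorem \ref{th:class}.

For part (i), Lemma \ref{l:A} gives $\omega\in\A$, with $\|\omega-1\|_\A$ controlled by the Besov norm. When $\omega\equiv1$, a ray with $\kappa=0$ is a segment of length $T$. So the GCC holds for $T>{\rm diam}\,\Omega$, and Theorem \ref{th:main} gives the first assertion.

For the second assertion, rescale $B(x_0,r)$ to the unit ball. Let $\chi\in\mc C^\infty_c$ equal $1$ near the closed unit ball. The maps
$$
f\longmapsto\chi\,\bigl(f(x_0+r\,\cdot\,)-f(x_0)\bigr)
$$
are uniformly bounded on $\A$, and they tend to $0$ on smooth functions as $r\to0$. So they tend to $0$ on $\omega$. We conclude by perturbation of the constant density $\omega(x_0)$.

For part (ii) it suffices to consider $s=s_p$ and $q>1$, because $B^{s_p}_{p,\infty}\subset B^s_{p,q}$ for $s<s_p$. The mechanism differs from the resonant one of \cite{CZ,FZ}. We bend a ray into a stable circle, and we use the classical fact that such a ray carries exponentially accurate quasimodes \cite{Ral1}.

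\paragraph{\emph{Step 1: a small waveguide.}}
Let $B$ be a ball of radius $2r_1$. With the origin at its centre, write
$$
x=(r\cos\theta,r\sin\theta,x'')\,,\qquad y=(r-r_1,x'')\in\R^{N-1}\,.
$$
Let $\chi(y)$ be a cut-off equal to $1$ near $0$. For large integers $K$, set
$$
\psi(y)=\frac{r_1^2-|y|^2}{r^2}-1\,,\qquad f_j=\chi(2^jy)\,\psi(y)\,,\qquad F=\frac1K\sum_{j=K+1}^{2K}f_j\;\in\;\mc C^\infty_c(B)\,.
$$
Since $\psi(0)=0$, we have $\|\nabla^lf_j\|_{L^p(\R^N)}\lesssim2^{j(l-s_p)}$ for every $l\geq0$. Hence $2^{is_p}\|\Delta_if_j\|_{L^p}\lesssim2^{-|i-j|}$, and
$$
\|F\|_{B^{s_p}_{p,q}}\lesssim K^{1/q-1}\,,\qquad\|F\|_{L^\infty}\lesssim2^{-K}\,.
$$
Both norms tend to $0$ as $K\to\infty$. On the other hand, $1+F=(r_1^2-|y|^2)/r^2$ in a solid torus $\mc T=\{|y|<\delta\}$.

\paragraph{\emph{Step 2: the density and the quasimodes.}}
Take disjoint balls $B_i$ that converge to the origin and do not contain it. In each of them choose $F_i$ as above, with both norms at most $\veps2^{-i}$. Set $\omega=1+\sum_iF_i$. Any domain $\Omega\ni0$ contains some $\overline{B_i}$, and we work in the corresponding torus $\mc T$.

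Let $v_k=e^{ik\theta}g_k(y)$, normalized in $L^2$, be the lowest Dirichlet eigenfunction of $-\Delta v=\lambda_k^2\,\omega v$ in $\mc T$ with angular number $k$. The Rayleigh quotient gives $\lambda_k\geq k/r_1$. Testing it on functions supported close to $y=0$, we see that $r_1\lambda_k/k\to1$. The equation for $g_k$ is
$$
-\frac1r\dv_y(r\nabla_yg_k)+\frac{k^2-\lambda_k^2r_1^2+\lambda_k^2|y|^2}{r^2}\,g_k=0\,.
$$
For large $k$, the potential is at least $c\lambda_k^2$ on $\{|y|\geq\delta/4\}$. Multiply by $r\,e^{2c'\lambda_k\phi}g_k$, where $c'$ is small and $\phi(y)$ goes from $0$ for $|y|\leq\delta/4$ to $1$ for $|y|\geq\delta/2$. We find that $v_k$ is exponentially small in $\lambda_k$ in $H^1(\{|y|>\delta/2\})$. By interior regularity, the same holds locally for all its derivatives. Cutting off in this region, we obtain $w_k\in\mc C^\infty_c(\mc T)$ such that $\|w_k\|_{L^2}\to1$ and $(\Delta+\lambda_k^2\omega)w_k$ is exponentially small in every Sobolev norm.

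\paragraph{\emph{Step 3: infinite loss.}}
Let $u_k$ solve \eqref{omega} with data $(w_k,i\lambda_kw_k)$, so that $E(u_k)\gtrsim\lambda_k^2$. The difference $z_k=u_k-e^{i\lambda_kt}w_k$ has zero data and an exponentially small source. This source is supported in $\mc T$, where $\omega$ is smooth. By energy estimates, each $\d_t^jz_k$ is exponentially small in $L^\infty(0,T;L^2)$. By the equation, it is then exponentially small in $L^\infty(0,T;H^2)$. Since $\d_\nu u_k=\d_\nu z_k$ on $\d\Omega$, estimate \eqref{loss} fails for all $m$ and $T$. This completes the proof of Theorem \ref{th:class}.\qed

\subsection{The geometric condition}

We now prove Theorem \ref{th:iff}. Sufficiency is part of Theorem \ref{th:main}. For necessity we use the scale invariance of $\|\cdot\|_\A$: deflecting a ray by an angle $\theta$ costs $O(\theta)$, however small the ball in which this is done.

If the GCC fails, there is a ray with $\kappa=0$. Its projection $x\in W^{2,1}(0,T)$ is a geodesic of $\rho A^{-1}$, of unit speed and contained in $\overline\Omega$. Take smooth coefficients $(\rho_1,A_1)$ at distance $\delta$ from $(\rho,A)$, and let $g_1=\rho_1A_1^{-1}$. Multiplying $\rho_1$ by $1+C\delta$, we make the $g_1$-length of $x$ larger than $T$. By \eqref{trace}, the total geodesic curvature of $x$ for $g_1$ is $O(\delta)$.

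Push $x$ slightly into $\Omega$ by the flow of an inward field, and approximate it in $W^{2,1}$ by a smooth curve. Inscribe in this curve a $g_1$-geodesic polygon with short sides. The polygon lies in $\Omega$, its length exceeds $T$, and its turning angles satisfy $\sum\theta_i=O(\delta)$. Moving the vertices slightly, we may assume that each of them lies only on the sides adjacent to it.

Around each vertex with $\theta_i>0$, take a ball of radius $r\ll\theta_i$ that meets no other side; we take these balls disjoint and inside $\Omega$. Round off the corner in the inner half of the ball, by a smooth arc whose curvature vector $k$ satisfies $|k|\lesssim\theta_i/r$ and $|\dot k|\lesssim\theta_i/r^2$. In Fermi coordinates $(s,y)$ around the arc, let $\phi_i$ be the function $k(s)\cdot y$, cut off at $|y|\sim r$ so as to be supported in the ball. It vanishes on the arc, its $g_1$-gradient equals $k$ there, and $|\nabla\phi_i|\lesssim\theta_i/r$. Hence $\|\phi_i\|_\A\lesssim\theta_i$.

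Let $\phi=\sum\phi_i$. The rounded curve is a geodesic of $e^{2\phi}g_1$. It lies in $\Omega$, and for small $r$ its length exceeds $T$. The smooth pair $(e^{2\phi}\rho_1,A_1)$ is at distance $O(\delta)$ from $(\rho,A)$. Gaussian beams along this geodesic \cite{Ral2} give solutions with $E(u)=1$ and $\mc O_T(u)\to0$. Since $\delta$ is arbitrary, Theorem \ref{th:iff} is proved.\qed

\section{Controllability results}

By the duality method of Lions \cite{Lions}, the two-sided estimate \eqref{two} has the following consequence. Its upper bound defines the solutions with Dirichlet data in $L^2$, by transposition, and its lower bound provides the controls.

\begin{thm}
Let $(\rho,A)$ be in $\A$ and satisfy $(H)$.
\begin{itemize}
\item[(i)] Assume that $(\emptyset,\Gamma,T)$ satisfies the GCC. For all $(y_0,\rho y_1)\in L^2(\Omega)\times H^{-1}(\Omega)$ there is $f\in L^2(]0,T[\times\Gamma)$ such that the solution of
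$$
\rho\,\d_t^2y-\dv(A\nabla y)=0\,,\qquad y_{|\d\Omega}=\mathbf 1_\Gamma f\,,\qquad(y,\d_ty)_{|t=0}=(y_0,y_1)
$$
is at rest at time $T$.
\item[(ii)] Assume that $(\Theta,\emptyset,T)$ satisfies the GCC. All the data in $H^1_0(\Omega)\times L^2(\Omega)$ can be driven to rest in time $T$ by a source $f\in L^2(]0,T[\times\Theta)$.
\end{itemize}
In both cases the norm of $f$ is bounded by a constant times the norm of the data. The constant is uniform in a neighbourhood of $(\rho,A)$ in $\tA$.
\end{thm}

\section{Further comments and results}

\begin{itemize}
\item[\textbf{(i)}] \textbf{Eigenfunction estimates.}
For $v\in\mc V_\lambda$, Proposition \ref{p:cluster} implies
$$
\|v\|_{L^\infty}+\lambda^{-1}\|\nabla v\|_{L^\infty}\,\lesssim\,\lambda^{(N-1)/2}\,\|v\|_{L^2}\,.
$$
This is the bound of the smooth case. So the strong localization of eigenfunctions found in \cite{CZ} for H\"older densities cannot occur in $\A$, up to the boundary included. For estimates on spectral clusters under Sobolev assumptions on the metric, see \cite{Blair}.

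\item[\textbf{(ii)}] \textbf{Limits of the results.}
We have assumed that the boundary is smooth and that the coefficients do not depend on time. Coefficients in $\tA\setminus\A$ are covered only as small perturbations. The necessity of the GCC for stable observability is proved only when the whole boundary is observed. Finally, Theorem \ref{th:class} is sharp as a statement on Besov classes. It does not exclude observability for rougher media with additional structure, such as those of \cite{DE,EIMO}.
\end{itemize}

{\small
\begin{thebibliography}{99}

\bibitem{Adams} D. R. Adams, \emph{A note on Choquet integrals with respect to Hausdorff capacity}, in: Function Spaces and Applications, Lecture Notes in Math. 1302, Springer, 1988.

\bibitem{AC} L. Ambrosio, G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014).

\bibitem{AFG} L. Ambrosio, G. Friesecke, J. Giannoulis, \emph{Passage from quantum to classical molecular dynamics in the presence of Coulomb interactions}, Comm. Partial Differential Equations 35 (2010).

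\bibitem{BLR} C. Bardos, G. Lebeau, J. Rauch, \emph{Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary}, SIAM J. Control Optim. 30 (1992).

\bibitem{Blair} M. D. Blair, \emph{Spectral cluster estimates for metrics of Sobolev regularity}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{Burq} N. Burq, \emph{Contr\^olabilit\'e exacte des ondes dans des ouverts peu r\'eguliers}, Asymptot. Anal. 14 (1997).

\bibitem{BDL1} N. Burq, B. Dehman, J. Le Rousseau, \emph{Measure propagation along a $\mc C^0$-vector field and wave controllability on a rough compact manifold}, arXiv:2306.01023.

\bibitem{BDL2} N. Burq, B. Dehman, J. Le Rousseau, \emph{Measure and continuous vector field at a boundary}, I and II, preprints (2024).

\bibitem{BDL3} N. Burq, B. Dehman, J. Le Rousseau, \emph{Semi-classical observation suffices for observability: wave and Schr\"odinger equations}, arXiv:2306.00536.

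\bibitem{BG} N. Burq, P. G\'erard, \emph{Condition n\'ecessaire et suffisante pour la contr\^olabilit\'e exacte des ondes}, C. R. Acad. Sci. Paris S\'er. I 325 (1997).

\bibitem{CZ} C. Castro, E. Zuazua, \emph{Concentration and lack of observability of waves in highly heterogeneous media}, Arch. Ration. Mech. Anal. 164 (2002).

\bibitem{DE} B. Dehman, S. Ervedoza, \emph{Observability estimates for the wave equation with rough coefficients}, C. R. Math. Acad. Sci. Paris 355 (2017).

\bibitem{EIMO} S. Ervedoza, A. Imba, A. Mercado, A. Osses, \emph{Observability of wave and plate equations with rough coefficients and interfaces: a multiplier approach}, arXiv:2608.00912.

\bibitem{FZ} F. Fanelli, E. Zuazua, \emph{Weak observability estimates for $1$-D wave equations with rough coefficients}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 32 (2015); arXiv:1305.0530.

\bibitem{FCZ} E. Fern\'andez-Cara, E. Zuazua, \emph{On the null controllability of the one-dimensional heat equation with BV coefficients}, Comput. Appl. Math. 21 (2002).

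\bibitem{GL} P. G\'erard, \'E. Leichtnam, \emph{Ergodic properties of eigenfunctions for the Dirichlet problem}, Duke Math. J. 71 (1993).

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{KT} H. Koch, D. Tataru, \emph{Carleman estimates and unique continuation for second-order elliptic equations with nonsmooth coefficients}, Comm. Pure Appl. Math. 54 (2001).

\bibitem{Leb} G. Lebeau, \emph{Contr\^ole de l'\'equation de Schr\"odinger}, J. Math. Pures Appl. 71 (1992).

\bibitem{Lions} J.-L. Lions, \emph{Exact controllability, stabilization and perturbations for distributed systems}, SIAM Rev. 30 (1988).

\bibitem{Mey} N. G. Meyers, \emph{An $L^p$-estimate for the gradient of solutions of second order elliptic divergence equations}, Ann. Scuola Norm. Sup. Pisa 17 (1963).

\bibitem{PV} B. Perthame, L. Vega, \emph{Morrey--Campanato estimates for Helmholtz equations}, J. Funct. Anal. 164 (1999).

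\bibitem{Ral1} J. Ralston, \emph{Trapped rays in spherically symmetric media and poles of the scattering matrix}, Comm. Pure Appl. Math. 24 (1971).

\bibitem{Ral2} J. Ralston, \emph{Gaussian beams and the propagation of singularities}, in: Studies in Partial Differential Equations, MAA Stud. Math. 23, 1982.

\bibitem{Sch} M. Schatzman, \emph{A class of nonlinear differential equations of second order in time}, Nonlinear Anal. 2 (1978).

\bibitem{Zw} M. Zworski, \emph{Semiclassical Analysis}, Grad. Stud. Math. 138, Amer. Math. Soc., 2012.

\end{thebibliography}
}

\end{document}
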